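\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{ThmIntro}{Theorem}
\newtheorem{RemIntro}[ThmIntro]{Remark}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}[Prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title[Least energy nodal solutions in the whole space]{Scalar field equations: existence and symmetry breaking of least energy nodal solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sign changing solutions of
\[
-\Delta u+u=\abs{u}^{p-1}u,\qquad u\in H^1(\R^N),
\]
for subcritical $p>1$. We ask whether one of them has least energy and whether it is radial.

First, for $N=2$ and $N\ge4$, we find a nodal solution whose energy is less than seven times that of the ground state. Then we show that a sequence of solutions cannot split into fewer than seven ground states. Hence, in these dimensions, a least energy nodal solution exists for every $p$. For $N=3$ we obtain existence when $p$ is close to $5$. Finally, we prove that in the plane no least energy nodal solution is radial when $p$ is large.
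\end{abstract}

\maketitle

\section{Introduction}

We consider the scalar field equation
\begin{equation*}\tag{$\mathcal P_p$}\label{P}
-\Delta u+u=\abs{u}^{p-1}u\quad\text{in }\R^N,\qquad u\in H^1(\R^N),
\end{equation*}
where $u$ is real valued, $N\ge2$, $p>1$, and $p<\frac{N+2}{N-2}$ if $N\ge3$. Its solutions are the critical points of
\[
\E(u)=\frac12\norm{u}^2-\frac1{p+1}\int_{\R^N}\abs{u}^{p+1},\qquad \norm{u}^2:=\int_{\R^N}\bigl(\abs{\nabla u}^2+u^2\bigr).
\]
The nontrivial solutions of one sign are the translates of $\pm Q$, where $Q$ is the positive radial ground state \cite{gnn,kwong}. We set $c_p:=\E(Q)$.

Many nodal, that is sign changing, solutions are known. There are infinitely many radial ones \cite{strauss,bl}. Nonradial ones were found by T.~Bartsch and M.~Willem \cite{bw} for $N=4$ and $N\ge6$, and by S.~Lorca and P.~Ubilla \cite{lu} for $N=5$. M.~Musso, F.~Pacard and J.~Wei \cite{mpw} constructed nonradial solutions for all $N\ge2$ by gluing a large number of copies of $\pm Q$ along a balanced network; see also \cite{ampw}. M.~Clapp and P.~N.~Srikanth \cite{cs} used symmetries to obtain nonradial solutions of small energy in higher dimensions. Much less is known about the first excited level
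\[
m_p:=\inf\{\E(u): u\text{ is a nodal solution of \eqref{P}}\}.
\]
T.~Weth \cite{weth} proved that $m_p>2c_p$. We call a nodal solution with energy $m_p$ a \emph{least energy nodal solution}. Does such a solution exist, and is it radial?

For the Dirichlet problem in a bounded domain, a least energy nodal solution is found by minimizing on the nodal Nehari set \cite{ccn}. In a ball it is not radial, because its Morse index is two \cite{ap}. Both arguments fail in $\R^N$. There the infimum on the nodal Nehari set is $2c_p$ and is not attained, so it gives neither a solution nor a bound on the Morse index. We know of no earlier answer to either question for \eqref{P}. In this paper we answer the first one for all $p$ when $N\ne3$, and the second one for large $p$ when $N=2$.

Our use of large exponents follows, and our existence proof resembles, the study by M.~Grossi, C.~Grumiau and F.~Pacella \cite{ggp} of low energy nodal solutions of the planar Lane--Emden problem. They fix the energy level with test functions made of bubbles and show that the solutions split into such bubbles. They then locate the bubbles by testing the equation with translations. As $p\to+\infty$ all the energies become explicit, the unit being the constant $8\pi e$ of X.~Ren and J.~Wei \cite{rw}. In \cite{ggp} two opposite bubbles are held in equilibrium by the boundary. In the whole space the bubbles must balance each other, and this takes at least seven of them.

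We begin with the energy level.

\begin{ThmIntro}\label{T1}
If $N=2$ or $N\ge4$, then \eqref{P} has a nodal solution with energy less than $7c_p$.
\end{ThmIntro}

The test function has one positive bump at the center of a regular hexagon and six negative bumps at the vertices. For polygons with at least seven sides attraction wins at first order, a geometric fact that also underlies \cite{mpw}. For the hexagon the first order terms cancel, and we have to find the sign of the next ones. This borderline case is needed because of the following result.

\begin{ThmIntro}\label{T2}
Let $N\ge2$, $k\ge2$ and $\sigma_1,\dots,\sigma_k\in\{-1,1\}$. Assume that $(u_n)$ is a sequence of solutions of \eqref{P} such that
\[
\Bigl\|u_n-\sum_{i=1}^k\sigma_iQ(\cdot-x_i^n)\Bigr\|\to0,\qquad \abs{x_i^n-x_j^n}\to+\infty\quad(i\ne j).
\]
Then $k\ge7$.
\end{ThmIntro}

The two thresholds match, and we get our existence result.

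\begin{ThmIntro}\label{T3}
If $N=2$ or $N\ge4$, then \eqref{P} has a least energy nodal solution for every subcritical $p>1$. Moreover, every sequence of nodal solutions whose energy tends to $m_p$ has a subsequence which, after translations, converges in $H^1(\R^N)$.
\end{ThmIntro}

The natural candidate for this solution is the radial one with one node. For large exponents in the plane it is the wrong one.

\begin{ThmIntro}\label{T4}
Let $N=2$. If $u_p$ are least energy nodal solutions and $v_p$ are radial nodal solutions of \eqref{P}, then
\[
\limsup_{p\to+\infty}p\norm{u_p}^2\le4.68\cdot8\pi e,\qquad \liminf_{p\to+\infty}p\norm{v_p}^2\ge4.85\cdot8\pi e.
\]
In particular, for $p$ large, no least energy nodal solution is radial about any point.
\end{ThmIntro}

The comparison behind Theorem~\ref{T4} has been made before for the Lane--Emden problem in a disc, within classes of symmetric functions. The radial level was computed in \cite{ggp2}. F.~Gladiali and I.~Ianni \cite{gi} found nonradial minimizers in classes with three, four and five fold symmetry. L.~Battaglia, I.~Ianni and A.~Pistoia \cite{bip} constructed solutions with one bubble surrounded by four or five opposite ones. Our test function is a piecewise logarithmic version of their four fold cluster.

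Our last result gives what we can prove in dimension three.

\begin{ThmIntro}\label{T5}
If $N\ge3$, then $m_p/c_p\to2$ as $p\to\frac{N+2}{N-2}$. If $N=3$, the conclusions of Theorem~\ref{T3} hold unless $m_p/c_p$ is an integer $\ge7$. In particular they hold for $p$ close to $5$.
\end{ThmIntro}

\begin{RemIntro}
We do not prove existence for all $p$ when $N=3$. The symmetry group used for Theorem~\ref{T1} then has orbits with only two points. We also do not determine the shape of the solutions in Theorem~\ref{T4}. We conjecture that they resemble the four fold cluster of \cite{bip}, so that $m_p/c_p\to\frac{25}{9}(\frac32)^{32/25}\approx4.67$.
\end{RemIntro}

The paper is organized as follows. Section~2 contains the variational setting, the interaction estimates and the proof of Theorem~\ref{T1}. In Section~3 we derive the system satisfied by the centers of the bumps and prove Theorems~\ref{T2} and~\ref{T3}. Section~4 treats large exponents in the plane and proves Theorem~\ref{T4}. Theorem~\ref{T5} is proved in Section~5.

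\section{Variational setting and estimates}

We write $\norm{\cdot}_q$ for the norm of $L^q(\R^N)$, and we set $u^+=\max(u,0)$, $u^-=\min(u,0)$ and
\[
f(t)=\abs{t}^{p-1}t,\qquad F(t)=\frac{\abs{t}^{p+1}}{p+1},\qquad \kappa=\frac12-\frac1{p+1}.
\]
On the Nehari manifold $\N:=\{v\ne0:\norm{v}^2=\norm{v}_{p+1}^{p+1}\}$ we have $\E(v)=\kappa\norm{v}^2$. Each $v\neq0$ has exactly one positive multiple in $\N$, and its energy is
\[
J(v):=\max_{t>0}\E(tv)=\kappa\biggl(\frac{\norm{v}^2}{\norm{v}_{p+1}^2}\biggr)^{\frac{p+1}{p-1}}.
\]
If $S_p:=\inf\norm{v}^2/\norm{v}_{p+1}^2$, then $c_p=\min_\N\E=\kappa S_p^{(p+1)/(p-1)}$. A nodal solution $u$ has $u^\pm\in\N$, so $m_p\ge2c_p$.

We use the following known facts.
\begin{itemize}
\item[(F1)] $Q$ is radially decreasing, $r^{(N-1)/2}e^rQ(r)$ has a finite positive limit at infinity, and $Q'(r)/Q(r)\to-1$ \cite{gnn}. In particular $Q\le Ce^{-\abs x}$ and $\abs{\nabla Q}\le CQ$.
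\item[(F2)] The kernel of $-\Delta+1-pQ^{p-1}$ in $H^1(\R^N)$ is spanned by $\partial_1Q,\dots,\partial_NQ$ \cite{kwong,cgnt}.
\item[(F3)] Let $(w_n)$ be bounded in $H^1(\R^N)$. Along a subsequence there are at most countably many nonzero weak limits $V_j$ of translates $w_n(\cdot+x^n_j)$ such that $\abs{x_i^n-x_j^n}\to+\infty$ for $i\ne j$ and
\[
\sum_j\norm{V_j}^2\le\lim\norm{w_n}^2,\qquad \sum_j\norm{V_j}_{p+1}^{p+1}=\lim\norm{w_n}_{p+1}^{p+1};
\]
see \cite{hk}. If the $w_n$ solve \eqref{P}, then the $V_j$ are finitely many solutions, $\norm{w_n-\sum_jV_j(\cdot-x_j^n)}\to0$ and $\E(w_n)\to\sum_j\E(V_j)$; see \cite[Chapter 8]{willem}.
\end{itemize}

For a closed subgroup $G$ of $O(N)$ let
\[
\M_G:=\{u\in H^1(\R^N): u\text{ is $G$-invariant},\ u^\pm\in\N\},\qquad m_G:=\inf_{\M_G}\E.
\]
Then $m_G\le J(v^+)+J(v^-)$ for every $G$-invariant sign changing $v$. The next lemma is of a standard type; compare \cite{ccn,cs}.

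\begin{Lem}\label{attain}
Assume that every $G$-orbit in $\R^N\setminus\{0\}$ has at least $k$ points and that $m_G<(k+1)c_p$. Then $m_G$ is attained by a nodal solution of \eqref{P}.
\end{Lem}

\begin{proof}
Let $(u_n)\subset\M_G$ be a minimizing sequence with $u_n\rightharpoonup u$. Put $v=u^+$ and $w_n=u_n^+-v\rightharpoonup0$. Along a subsequence $\norm{w_n}^2\to A$ and $\norm{w_n}_{p+1}^{p+1}\to B$. By the Brezis--Lieb lemma,
\begin{equation}\label{BL}
\norm{v}^2+A=\norm{v}_{p+1}^{p+1}+B=\lim\norm{u_n^+}^2>0.
\end{equation}
Apply (F3) to $(w_n)$. For each $j$ we have $\abs{x_j^n}\to+\infty$. By the assumption on the orbits, along a subsequence $x_j^n$ has $k$ images under $G$ whose mutual distances diverge. Since $w_n$ is $G$-invariant, $k\norm{V_j}^2\le A$. Therefore
\[
B\le S_p^{-\frac{p+1}2}\sum_j\norm{V_j}^{p+1}\le S_p^{-\frac{p+1}2}(A/k)^{\frac{p-1}2}A.
\]
Suppose that $v=0$ or $\norm{v}^2>\norm{v}_{p+1}^{p+1}$. Then \eqref{BL} gives $B\ge A$ and $B>0$, so the last inequality gives $\kappa A\ge kc_p$. As $\E(u_n^-)\ge c_p$, we get $m_G\ge(k+1)c_p$, a contradiction.

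Hence $v\ne0$ and $tv\in\N$ for some $t\le1$, so that $J(u^+)\le\kappa\norm{v}^2\le\lim\E(u_n^+)$. The same holds for $u^-$. After multiplying $u^+$ and $u^-$ by positive constants we obtain a minimizer, which we still call $u$.

Suppose that $\varphi:=-\nabla\E(u)\ne0$; this function is $G$-invariant. Choose $\delta\in(0,1)$ such that, for $(s,t)\in D:=[1-\delta,1+\delta]^2$ and $0\le\tau\le\delta$, the function $z=su^++tu^-+\tau\varphi$ changes sign and satisfies $\E'(z)\varphi<0$. Take $\tau=\eta(s,t)$, where $\eta:D\to[0,\delta]$ is continuous, vanishes on $\partial D$ and is positive at $(1,1)$. Then $\E(z)<m_G$ on all of $D$. By the Poincar\'e--Miranda theorem, $\E'(z)z^+$ and $\E'(z)z^-$ vanish at a common point of $D$. There $z\in\M_G$, a contradiction.
\end{proof}

We now estimate sums of distant bumps, in the spirit of \cite{bahrili}. Given points $x_1,\dots,x_k$ and signs $\sigma_i$, we set
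\begin{gather*}
r_{ij}=\abs{x_i-x_j},\qquad R=\min_{i\ne j}r_{ij},\qquad Q_i=Q(\cdot-x_i),\\
U=\sum_i\sigma_iQ_i,\qquad h=f(U)-\sum_i\sigma_iQ_i^p.
\end{gather*}
Let $q_1(x)\ge q_2(x)\ge\cdots$ be the numbers $Q_i(x)$ in decreasing order. The notation $A=O^*(e^{-\theta R})$ means that $\abs A\le C_\varepsilon e^{-(\theta-\varepsilon)R}$ for every $\varepsilon>0$, with $C_\varepsilon$ independent of the points. Finally, let
\[
\theta_p:=\min\Bigl\{\sqrt3,\frac{p+1}2\Bigr\}.
\]

\begin{Lem}\label{inter}
The following estimates hold.
\begin{itemize}
\item[(i)] $\int q_1^aq_2^b=O^*(e^{-\min\{b,(a+b)/2\}R})$ for $a\ge0$ and $b>0$.
\item[(ii)] $\abs h\le Cq_1^{p-1}q_2$ and $\norm{h}_2^2=O^*(e^{-\min\{2,p\}R})$.
\item[(iii)] $\int q_1^{p-1}q_2q_3=O^*(e^{-\theta R})$ for some $\theta>\theta_p$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $d_1\le d_2\le\cdots$ be the distances from $x$ to the points, so that $q_j\le Ce^{-d_j}$. We have $d_2\ge\max\{R-d_1,R/2\}$, whence $ad_1+bd_2\ge\min\{b,\frac{a+b}2\}R$. We keep a small fraction of the exponent in order to integrate, and (i) follows. The pointwise bound in (ii) follows from the mean value theorem, applied at the largest term of $U$. The bound on $\norm h_2$ then follows from (i).

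For (iii), the three nearest points satisfy $3R^2\le3(d_1^2+d_2^2+d_3^2)$, so $d_3\ge R/\sqrt3$. Thus
\[
(p-1)d_1+d_2+d_3\ge(p-1)d_1+\max\Bigl\{R-d_1,\frac R2\Bigr\}+\max\Bigl\{R-d_1,\frac R{\sqrt3}\Bigr\}.
\]
The right-hand side is piecewise linear in $d_1\ge0$. Its minimum is taken at $0$, at $R/2$ or at $R-R/\sqrt3$, where it equals $R$ times, respectively,
\[
2,\qquad \frac p2+\frac1{\sqrt3},\qquad \frac{p+1}2+\Bigl(\frac1{\sqrt3}-\frac12\Bigr)(3-p).
\]
The first two numbers exceed $\theta_p$. The third exceeds $\frac{p+1}2$ if $p<3$ and is at least $2$ if $p\ge3$.
\end{proof}

Let $\mathbf e$ be a unit vector. We put $Q^{(r)}=Q(\cdot-r\mathbf e)$ and
\[
I(r):=\int Q^pQ^{(r)},\qquad W_\pm(r):=\E(Q\pm Q^{(r)})-2c_p.
\]
By the equation, $I(r)$ is the $H^1$ scalar product of $Q$ and $Q^{(r)}$.

\begin{Lem}\label{pairs}
For $r$ large,
\[
W_+(r)\le-C^{-1}Q(r+1),\qquad W_+(r)+W_-(r)\le-C^{-1}Q(r/2+1)^{p+1}.
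\]
\end{Lem}

\begin{proof}
Write $a=Q(x)$ and $b=Q^{(r)}(x)$, and let $H$ be the half-space $\{a\ge b\}$. On $H$, Taylor's formula gives
\[
F(a+b)\ge F(a)+a^pb+\frac p2a^{p-1}b^2\ge F(a)+F(b)+a^pb.
\]
By reflection $I(r)=\int_H(a^pb+ab^p)$. Hence
\[
W_+(r)=I(r)-2\int_H\bigl(F(a+b)-F(a)-F(b)\bigr)\le-\int_Hab\,(a^{p-1}-b^{p-1}).
\]
The last integrand is nonnegative, and integrating it over $B(0,1)$ gives the first estimate.

For the second one, let $q=p+1>2$. We have
\[
W_+(r)+W_-(r)=-\frac1q\int\bigl(\abs{a+b}^q+\abs{a-b}^q-2a^q-2b^q\bigr).
\]
By convexity the integrand is at least $2\bigl((a^2+b^2)^{q/2}-a^q-b^q\bigr)$. This expression is nondecreasing in $a$ and in $b$, so it is at least $2(2^{q/2}-2)\min\{a,b\}^q$. It remains to integrate over $B(r\mathbf e/2,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Write $\R^N=\R^2\times\R^{N-2}$. Let $G$ be generated by the rotation of angle $\pi/3$ in $\R^2$ and by $O(N-2)$. As $N\ne3$, all orbits in $\R^N\setminus\{0\}$ have at least six points. By Lemma~\ref{attain} it is enough to prove that $m_G<7c_p$.

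Let $x_1,\dots,x_6$ be the vertices of a regular hexagon of side $R$ in $\R^2\times\{0\}$, centered at $x_7=0$. Take $\sigma_7=1$ and $\sigma_i=-1$ for $i\le6$. Then $U$ is $G$-invariant.

For real numbers with $\abs{t_1}\ge\abs{t_2}\ge\dots\ge\abs{t_7}$ we have
\begin{equation}\label{three}
\Bigl|F\Bigl(\sum_it_i\Bigr)-\sum_iF(t_i)-\sum_{i<j}\bigl(F(t_i+t_j)-F(t_i)-F(t_j)\bigr)\Bigr|\le C\abs{t_1}^{p-1}\abs{t_2t_3}.
\end{equation}
Indeed, up to errors of this size, $F(\sum t_i)$ equals $F(t_1+t_2)+f(t_1)\sum_{j\ge3}t_j$, and the term of the pair $(1,j)$ with $j\ge3$ equals $f(t_1)t_j$. The terms $F(t_j)$ with $j\geq3$ and the terms of the pairs with $i\ge2$ are themselves of this size.

The quadratic part of $\E(U)$ is exactly a sum over points and pairs. Counting the $21$ pairs, and using \eqref{three} and Lemma~\ref{inter}(iii), we get
\[
\E(U)=7c_p+6\bigl(W_+(R)+W_-(R)\bigr)+6W_+(\sqrt3R)+3W_+(2R)+O^*(e^{-\theta R})
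\]
with $\theta>\theta_p$. By Lemma~\ref{pairs} and (F1),
\begin{equation}\label{gain}
\E(U)\le7c_p-e^{-(\theta_p+o(1))R}\qquad\text{as }R\to+\infty.
\end{equation}

The norms $\norm{U^\pm}$ stay between two positive constants, and
\[
\norm{U^\pm}^2-\norm{U^\pm}_{p+1}^{p+1}=\E'(U)U^\pm=-\int hU^\pm.
\]
So the maximum of $t\mapsto\E(tU^\pm)$ is taken at $t=1+O(\norm h_2)$, and $J(U^\pm)\le\E(U^\pm)+C\norm h_2^2$. Since $\min\{2,p\}>\theta_p$, Lemma~\ref{inter}(ii) and \eqref{gain} give, for $R$ large,
\[
m_G\le J(U^+)+J(U^-)\le\E(U)+C\norm h_2^2<7c_p.\qedhere
\]
\end{proof}

\section{Asymptotic behavior}

In Subsections 3.1 and 3.2, $(u_n)$ is a sequence as in Theorem~\ref{T2}. We drop the index $n$ and keep the notation of Section~2, so that $R\to+\infty$.

\subsection{Control of the remainder}

We move each $x_i$ within distance $1$ so as to minimize $\norm{u-U}$. The displacements tend to zero, so the minimum is interior. Thus $w:=u-U$ tends to zero in $H^1$ and is $H^1$-orthogonal to all the functions $\partial_lQ_i$. It solves
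\begin{equation}\label{eqw}
Lw:=-\Delta w+w-f'(U)w=h+g,\qquad g:=f(U+w)-f(U)-f'(U)w.
\end{equation}
We have
\begin{equation}\label{g}
\begin{aligned}
\abs g&\le C(w^2+\abs w^p)&&\text{if }p\ge2,\\
\abs g&\le C\min\{\abs w^p,\abs U^{p-2}w^2\}&&\text{if }p<2.
\end{aligned}
\end{equation}

\begin{Lem}\label{rem}
We have $\norm w^2=O^*(e^{-\min\{2,p\}R})$.
\end{Lem}

\begin{proof}
We claim that $\norm w\le C\norm{Lw}_{H^{-1}}$. If not, along a subsequence $z=w/\norm w$ satisfies $Lz\to0$ in $H^{-1}$. Every weak limit of $z(\cdot+x_i)$ lies in the kernel described in (F2) and is orthogonal to it, so it is zero. As $f'(U)\le C\sum_iQ_i^{p-1}$, we get $\int f'(U)z^2\to0$. Then $1=\langle Lz,z\rangle+\int f'(U)z^2\to0$, which proves the claim.

By \eqref{g} and the Sobolev inequality, $\norm g_{H^{-1}}=o(\norm w)$. Hence $\norm w\le C\norm h_2$, and Lemma~\ref{inter}(ii) applies.
\end{proof}

\subsection{The system satisfied by the centers}

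The next result plays the role of the system for the concentration points in \cite{ggp}.

\begin{Prop}\label{balance}
For every $i$,
\[
\sum_{j\ne i}\sigma_j\,I'(r_{ij})\,\frac{x_i-x_j}{r_{ij}}=o\bigl(Q(R)\bigr).
\]
Moreover $I'(r)/Q(r)$ has a finite negative limit as $r\to+\infty$.
\end{Prop}

\begin{proof}
Call a quantity \emph{negligible} if it is $O^*(e^{-\theta R})$ for some $\theta>1$. By (F1) it is then $o(Q(R))$. We test \eqref{eqw} with $Z=\partial_lQ_i$, which satisfies $\abs Z\le CQ_i$ and $-\Delta Z+Z=f'(Q_i)Z$. This gives
\begin{equation}\label{test}
\int hZ=\int\bigl(f'(Q_i)-f'(U)\bigr)Zw-\int gZ.
\end{equation}

We have $\abs{f'(Q_i)-f'(U)}\,Q_i\le Cq_1^{p-1}q_2$. This follows from the mean value theorem where $Q_i\ge2kq_2$, and it is immediate elsewhere. By Lemmas~\ref{inter} and~\ref{rem}, the first integral on the right of \eqref{test} is negligible.

If $p\ge2$, then $\abs{\int gZ}\le C\norm w^2$ by \eqref{g}, which is negligible. If $p<2$, we use $Q_i\le\abs U+kq_2$ and \eqref{g} to get $\abs{gZ}\le Cw^2+C\abs w^pq_2$. Moreover
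\[
\int\abs w^pq_2\le\norm w_2^p\,\norm{q_2}_{2/(2-p)}=O^*\bigl(e^{-(p^2+1)R/2}\bigr).
\]
So $\int gZ$ is negligible in both cases, and hence so is $\int hZ$.

Next we have
\[
\Bigl|h-f'(Q_i)\sum_{j\ne i}\sigma_jQ_j\Bigr|\,Q_i\le C\bigl(q_1^{p-1}q_2^2+q_1q_2^p\bigr).
\]
Where $Q_i=q_1$, this follows by expanding $f(U)$ at $\sigma_iQ_i$. Elsewhere $Q_i\le q_2$, and we estimate the two terms on the left separately. By Lemma~\ref{inter}(i) the integral of the right-hand side is negligible. Since
\[
\int f'(Q_i)\,\partial_lQ_i\,Q_j=\int\partial_l(Q_i^p)\,Q_j=-I'(r_{ij})\frac{(x_i-x_j)_l}{r_{ij}},
\]
the first assertion follows.

Finally, by (F1), $Q(r)^{-1}\partial_rQ(y-r\mathbf e)\to-e^{y\cdot\mathbf e}$, and this quotient is bounded by $Ce^{\abs y}(1+\abs y)^{(N-1)/2}$. As $p>1$, dominated convergence gives $I'(r)/Q(r)\to-\int Q^pe^{y\cdot\mathbf e}$.
\end{proof}

\subsection{Balanced configurations}

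We call \emph{balanced configuration} a family of points $y_1,\dots,y_k\in\R^N$ with real weights $\omega_{ij}=\omega_{ji}$, $i\neq j$, such that:
\begin{itemize}
\item $\abs{y_i-y_j}\ge1$ for $i\ne j$, with equality whenever $\omega_{ij}\ne0$;
\item for each $i$ some $\omega_{ij}$ is nonzero, and $\sum_{j\ne i}\omega_{ij}(y_i-y_j)=0$.
\end{itemize}
The pairs with $\omega_{ij}\ne0$ are called edges. A regular hexagon together with its center is an example.

\begin{Lem}\label{plane}
A balanced configuration contained in a plane has at least seven points.
\end{Lem}

\begin{proof}
Let $y_i$ be a vertex of the convex hull. The directions of its edges are linearly dependent, and no two of them are equal or opposite. So there are at least three of them. Any two form an angle of at least $\pi/3$, because their other endpoints are at distance at least $1$. Hence the hull is a polygon whose angles are all at least $2\pi/3$, and it has at least six vertices.

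If $k=6$, all the points are vertices and all the angles equal $2\pi/3$. The edges at each vertex then run along the two sides and the bisector. So the hull is a regular hexagon of side $1$, and the edge along a bisector ends at its center. This would be a seventh point.
\end{proof}

In higher dimensions we use the stress matrix of rigidity theory \cite{connelly}.

\begin{Prop}\label{seven}
Every balanced configuration in $\R^N$ has at least seven points.
\end{Prop}

\begin{proof}
Assume that $k\le6$. Let $M$ be the symmetric matrix with $M_{ij}=-\omega_{ij}$ for $i\ne j$ and $M_{ii}=\sum_{j\ne i}\omega_{ij}$. No row of $M$ is zero. Each row, and hence each vector $v$ in the range of $M$, is an affine dependence:
\begin{equation}\label{dep}
\sum_jv_j=0,\qquad\sum_jv_jy_j=0.
\end{equation}
So the points span an affine space of dimension at most $k-1-\operatorname{rank}M$, and Lemma~\ref{plane} gives $\operatorname{rank}M\le2$. Moreover
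\[
\operatorname{tr}M=\sum_{i\ne j}\omega_{ij}\abs{y_i-y_j}^2=2\sum_iy_i\cdot\sum_{j\ne i}\omega_{ij}(y_i-y_j)=0.
\]
Thus $M$ has one positive and one negative eigenvalue. We can write
\[
M_{ij}=a_ib_j+a_jb_i,
\]
where the vectors $a$ and $b$ span the range of $M$ and $(a_i,b_i)\ne(0,0)$ for all $i$.

Let $D_{ij}=\abs{y_i-y_j}^2-1\ge0$ for $i\ne j$ and $D_{ii}=0$, so that $D_{ij}M_{ij}=0$ for all $i,j$. If $v$ satisfies \eqref{dep}, then
\[
(Dv)_i-v_i=\sum_jv_j\abs{y_i-y_j}^2=\sum_jv_j\abs{y_j}^2,
\]
which does not depend on $i$. So there are constants $\alpha,\beta$ with $(Da)_i=a_i+\alpha$ and $(Db)_i=b_i+\beta$. It follows that
\begin{equation}\label{conic}
0=\sum_jD_{ij}M_{ij}=2a_ib_i+\beta a_i+\alpha b_i\qquad\text{for all }i.
\end{equation}

We claim that $a_ib_i=0$ for all $i$. Suppose that $a_ib_i\ne0$, and put $s=\alpha/a_i$ and $t=\beta/b_i$. By \eqref{conic}, $s+t=-2$. If $D_{ij}>0$, then $M_{ij}=0$, so $(a_j,b_j)=\lambda(a_i,-b_i)$ with $\lambda\ne0$. Now \eqref{conic} for the index $j$ gives $s-t=-2\lambda$, that is $\lambda=1+t$. Therefore
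\[
(1+t)\,a_i\sum_jD_{ij}=(Da)_i=(1+s)\,a_i=-(1+t)\,a_i.
\]
As $\sum_jD_{ij}\ge0$, we get $s=t=-1$, and so $a_ib_i=\alpha\beta$. Hence all the nonzero products $a_ib_i$ are equal. Their sum is $\frac12\operatorname{tr}M=0$, and the claim follows.

So $a$ and $b$ have disjoint nonempty supports $A$ and $B$, and every pair in $A\times B$ is an edge. The points indexed by $A$ thus lie on a sphere, and by \eqref{dep} they are affinely dependent. Three points of a sphere are never collinear, so $A$ has at least four elements. The same holds for $B$. Then $k\ge8$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Along a subsequence the limits
\[
\omega_{ij}:=\sigma_i\sigma_j\lim\frac{I'(r_{ij})}{I'(R)}
\]
exist. By (F1) and Proposition~\ref{balance} they are finite, and $\omega_{ij}\ne0$ only if $r_{ij}-R$ stays bounded. We may assume that $r_{12}=R$, so that $\omega_{12}\ne0$. Consider the indices connected to $1$ by a chain of nonzero weights. For them we may assume that $(x_i-x_1)/R\to y_i$. Multiplying the relation of Proposition~\ref{balance} by $\sigma_i/I'(R)$ and passing to the limit, we see that these points form a balanced configuration. By Proposition~\ref{seven}, $k\ge7$.
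\end{proof}

\subsection{Minimizing sequences}

\begin{Prop}\label{alt}
Let $N\ge2$. If $m_p/c_p$ is not an integer $\ge7$, the conclusions of Theorem~\ref{T3} hold.
\end{Prop}

\begin{proof}
Let $(u_n)$ be nodal solutions with $\E(u_n)=\kappa\norm{u_n}^2\to m_p$. By (F3), a subsequence splits into nontrivial solutions $V_1,\dots,V_k$ with $m_p=\sum_j\E(V_j)$. If some $V_j$ changes sign, then $\E(V_j)\ge m_p$ and so $k=1$. In this case $V_1$ is a least energy nodal solution, and translates of $u_n$ converge to it.

Otherwise each $V_j$ is a translate of $\pm Q$ and $m_p=kc_p$. As $m_p\ge2c_p$, we have $k\ge2$. Theorem~\ref{T2} then gives $k\ge7$, which is excluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Theorem~\ref{T1} we have $m_p<7c_p$, so Proposition~\ref{alt} applies.
\end{proof}

\section{Estimates for large exponents}

In this section $N=2$ and $p\to+\infty$. We measure radii on the scale
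\[
\rho(t):=e^{-pt/4},\qquad t\ge0.
\]
For $0\le s<t$, let $\ell_{s,t}$ be the radial function which equals $1$ for $\abs x\le\rho(t)$, vanishes for $\abs x\ge\rho(s)$, and is affine in $\log\abs x$ in between. These Moser functions replace the Liouville bubbles used as test functions in \cite{ggp}. They satisfy
\begin{equation}\label{moser}
p\int\abs{\nabla\ell_{s,t}}^2=\frac{8\pi}{t-s},\qquad\int\ell_{s,t}^2=O(p^{-2}).
\end{equation}

\begin{Lem}\label{upper}
Let $G$ be generated by the rotation of angle $\pi/2$. Then
\[
\limsup_{p\to+\infty}\frac{p\,m_G}{\kappa}\le4.68\cdot8\pi e.
\]
\end{Lem}

\begin{proof}
Let $\xi_1,\dots,\xi_4$ be a $G$-orbit on the circle of radius $3\rho(0.2)$. We set
\begin{align*}
v_1(x)&=e^{0.75}\,\ell_{0.5,\,1.5}(x),\\
v_2(x)&=0.7\bigl(\ell_{0,\,0.2}(x/5)-\ell_{0.2,\,0.5}(x)\bigr)+(e^{0.35}-0.7)\sum_{j=1}^4\ell_{0.2,\,0.7}(x-\xi_j).
\end{align*}
These functions are nonnegative and $G$-invariant, and $v_1v_2=0$. The gradients of the six functions that make up $v_2$ have disjoint supports. By \eqref{moser},
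\[
\frac p{8\pi}\bigl(\norm{v_1}^2+\norm{v_2}^2\bigr)\to e^{1.5}+0.49\Bigl(5+\frac{10}3\Bigr)+8(e^{0.35}-0.7)^2.
\]
The limit is less than $4.482+4.084+4.137=12.703$, which is less than $4.68\,e$.

Each $v_i$ equals $e^{t/2}$ on a disc of radius $\rho(t)$, with $t=1.5$ for $v_1$ and $t=0.7$ for $v_2$. Hence $\norm{v_i}_{p+1}\ge1$. For $p$ large we also have $\norm{v_i}\le1$, so $J(v_i)\le\kappa\norm{v_i}^2$. Applying this to the sign changing function $v_1-v_2$, we get $m_G\le\kappa(\norm{v_1}^2+\norm{v_2}^2)$.
\end{proof}

The first estimate in the next lemma is the analogue of the bound of \cite{rw}.

\begin{Lem}\label{lower}
We have $\liminf p\,c_p/\kappa\ge8\pi e$. Moreover, radial nodal solutions $v_p$ of \eqref{P} satisfy $\liminf p\norm{v_p}^2\ge4.85\cdot8\pi e$.
\end{Lem}

\begin{proof}
Let $v\in H^1(\R^2)$ be radial, and let $\norm v_{>r}$ be its $H^1$ norm on $\{\abs x>r\}$. Integrating $(v^2)'$ from $r$ to infinity gives
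\begin{equation}\label{str}
2\pi r\,v(r)^2\le\norm v_{>r}^2.
\end{equation}
For $0\le s<t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{ann}
p\int_{\rho(t)<\abs x<\rho(s)}\abs{\nabla v}^2\ge8\pi\,\frac{\bigl(v(\rho(t))-v(\rho(s))\bigr)^2}{t-s}.
\end{equation}
Combining \eqref{ann} for $s=0$ with \eqref{str} for $r=1$, we get
\begin{equation}\label{out}
p\norm v_{>\rho(t)}^2\ge8\pi\,\frac{v(\rho(t))^2}{t+4/p}.
\end{equation}

Fix $\nu\in(0,1)$. By the H\"older and Sobolev inequalities, $\int\abs x^{-2\nu}v^2\le C_\nu\norm v^2$. If $v\in\N$, then
\[
\norm v^2=\norm v_{p+1}^{p+1}\le C_\nu\norm v^2\sup_{r>0}r^{2\nu}\abs{v(r)}^{p-1}.
\]
So there is $r>0$ with $r^{2\nu}\abs{v(r)}^{p-1}\ge1/(2C_\nu)$. If $r\ge1$ and $p$ is large, \eqref{str} gives $\norm v^2\ge1$, and the bounds we want are trivial. We may therefore assume that $r=\rho(t)$ with $t>0$. Then, uniformly in $v$,
\begin{equation}\label{peak}
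v(\rho(t))^2\ge(1-o(1))\,e^{\nu(t+4/p)}.
\end{equation}

For $v=Q$, \eqref{out}, \eqref{peak} and the inequality $e^X\ge eX$ give $p\norm Q^2\ge(1-o(1))\,\nu\,8\pi e$. Letting $\nu\to1$ proves the first assertion.

Now choose a circle on which $v_p$ vanishes and on both sides of which it is not identically zero. The restrictions of $v_p$ to the two sides belong to $\N$, and we apply \eqref{peak} to each. We obtain $t_1>t_0>t_2>0$ such that $v_p(\rho(t_0))=0$ and \eqref{peak} holds at $t_1$ and at $t_2$. Put
\[
X=\nu(t_1-t_0),\qquad Y=\nu(t_0-t_2),\qquad Z=\nu(t_2+4/p).
\]
We use \eqref{ann} on the two annuli and \eqref{out} outside them. This gives
\[
\frac{p\norm{v_p}^2}{8\pi}\ge(1-o(1))\,\nu\,e^Z\Bigl(\frac{e^{X+Y}}X+\frac1Y+\frac1Z\Bigr).
\]
We have $e^X/X\ge e$ and $e^{1+Y}\ge e^{3/2}(Y+\frac12)$, with $e^{3/2}>4.48$. Hence
\[
\frac{e^{X+Y}}X+\frac1Y\ge2.24+2\sqrt{4.48}>6.47.
\]
Finally $e^Z\ge e^{1/3}(Z+\frac23)$, so by the Cauchy--Schwarz inequality
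\[
e^Z\Bigl(\frac1Z+6.47\Bigr)\ge e^{1/3}\Bigl(1+\sqrt{\tfrac23\cdot6.47}\Bigr)^2>1.395\cdot9.46>4.85\,e.
\]
We conclude by letting $\nu\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $G$ be as in Lemma~\ref{upper}. By Lemmas~\ref{upper} and~\ref{lower}, $m_G<5c_p$ for $p$ large. Lemma~\ref{attain} with $k=4$ shows that $m_G$ is the energy of a nodal solution. Hence $\kappa\norm{u_p}^2=m_p\le m_G$, and Lemma~\ref{upper} gives the first estimate. The second one is in Lemma~\ref{lower}. As \eqref{P} is invariant under translations, the last assertion follows.
\end{proof}

\section{Exponents close to the critical one}

\begin{proof}[Proof of Theorem~\ref{T5}]
Let $N\ge3$, let $2^*=\frac{2N}{N-2}$, and let $S$ be the best constant in $S\norm v_{2^*}^2\le\norm{\nabla v}_2^2$. By interpolation,
\[
\norm v_{p+1}^2\le\norm v_2^{2(1-\vartheta)}\norm v_{2^*}^{2\vartheta}\le S^{-\vartheta}\norm v^2,
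\]
where $\vartheta\to1$ as $p+1\to2^*$. Hence $\liminf c_p\ge S^{N/2}/N$.

Given $\varepsilon>0$, choose a radial nonnegative $v\in C_c^\infty(\R^N\setminus\{0\})$ with $\norm{\nabla v}_2^2<(S+\varepsilon)\norm v_{2^*}^2$. Concentrating $v$ at two small and very different scales, we obtain radial functions $v_1,v_2$ with disjoint supports and $\norm{v_i}^2<(S+\varepsilon)\norm{v_i}_{2^*}^2$. For $G=O(N)$, Lemma~\ref{attain} applies with every $k$. So $m_p\le m_G\le J(v_1)+J(v_2)$, and
\[
\limsup_{p+1\to2^*}m_p\le\frac2N(S+\varepsilon)^{N/2}.
\]
As $m_p\ge2c_p$, we get $m_p/c_p\to2$. The assertions for $N=3$ now follow from Proposition~\ref{alt}.
\end{proof}

\end{document}
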